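\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{McDiarmid's Inequality and Reverse Hypercontractivity on HDX}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that McDiarmid's inequality holds on every high dimensional expander (HDX) below the trickling-down threshold, however sparse. Let $X$ be a connected $d$-uniform complex whose top links have one-sided expansion $\frac{\lambda}{d-1}$ with $\lambda<1$. If $F:X(d)\to\R$ changes by at most $1$ when one vertex is replaced, then
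\[
\Pr\big[|F-\E F|\ge y\big]\le 2\exp\Big(-\Omega\Big((1-\lambda)\frac{y^2}{d}\Big)\Big)\qquad(0\le y\le d).
\]
The exponent is optimal up to a universal constant. Gaussian tails of this kind were known for averages of local functions. For general $F$ the best known tail was $\exp(-\Omega_\lambda(y/\sqrt d))$.

We also prove reverse hypercontractivity with leading constant $1$ on every spectrally independent complex, and show that the inequality characterizes spectral independence. As further consequences we obtain Bernstein bounds for inclusion sampling, and a $d^{\Omega(d)}$ degree lower bound for HDX that needs no regularity.
\end{abstract}

\section{Introduction}

High dimensional expanders are useful largely because a random hyperedge behaves like a tuple of independent samples, even when each vertex lies in boundedly many hyperedges. The basic test of this behavior is concentration of measure. Suppose $X$ is a $d$-uniform HDX and $F$ is a function of a hyperedge that no single vertex can change by more than $1$. Is it true that
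\begin{equation}\label{eq:question}
\Pr_{s\in X(d)}\big[|F(s)-\E F|\ge y\big]\overset{?}{\le}2\exp(-\Omega(y^2/d))\,?
\end{equation}
For independent samples this is McDiarmid's inequality \cite{McD89}.

Dikstein and Hopkins \cite{DH24} proved optimal tails for \emph{lifted} functions, which average a fixed function over the $i$-subsets of $s$. Their theorem requires exponentially strong expansion or passing to a low skeleton. Das, Hopkins, Ray and Tung \cite{DHRT26} recently removed this requirement, proving optimal bounds for lifted functions all the way to the trickling-down (TD) threshold. Bafna and Tjowasi \cite{BT26} obtained related bounds concurrently.

For general $F$, the best known bound remained $\exp(-\Omega(y/\sqrt d))$ \cite{DH24}. The usual proofs of \eqref{eq:question} are not available here. Bounded-degree complexes have no uniform modified log-Sobolev inequality, and revealing one vertex can move the conditional mean of $F$ by $\Omega(d)$. We show that \eqref{eq:question} is nevertheless true.

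\begin{theorem}[McDiarmid on HDX (Informal)]
Every complex below the TD threshold satisfies \eqref{eq:question} for all $y\le d$, with the optimal dependence on its distance from the threshold.
\end{theorem}

The second main theorem of \cite{DH24} is reverse hypercontractivity, $\langle f,T_\rho g\rangle\ge C\|f\|_p\|g\|_p$. It holds for large $d$ and some $C,p>0$, and by \cite{DHRT26} it extends to the threshold. The classical inequality has $C=1$, so it is exact on constant functions. We recover that form and identify the complexes that satisfy it.

\begin{theorem}[Reverse Hypercontractivity (Informal)]
A complex is $O(K)$-spectrally independent if and only if all its links satisfy $\langle f,T_\rho g\rangle\ge\|f\|_p\|g\|_p$ for all $\rho$, with $p=(1-\rho)^{O(K)}$.
\end{theorem}

\paragraph{Applications.} The entropy inequality behind the second theorem gives a variance-sensitive version of optimal inclusion sampling. It also shows that sparse HDX have super-exponential degree even when their links are very unbalanced, which was asked in \cite[Section 9.2]{DH24}.

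\section{Main Results and Proof Overview}

\subsection{Background}

A \textbf{$d$-uniform complex} $X$ is a finite family $X(d)$ of $d$-sets with a positive probability distribution $\mu$. We write $X(j)$ for the $j$-subsets of these sets, and $\mu_j$ for the law of a uniformly random $j$-subset of $s\sim\mu$. The \textbf{link} of $t\in X(d-m)$ is the $m$-uniform complex whose measure $\mu^t$ is the law of $s\setminus t$ given $t\subseteq s$. We call $m$ its co-dimension, and count $X$ as the link of $\emptyset$. A link is a \textbf{$\gamma$-expander} if the random walk on its base graph has second eigenvalue at most $\gamma$. All expansion in this paper is one-sided.

For $0<\lambda<1$, $X$ is \textbf{$\lambda$-TD} if every link of co-dimension at least $2$ has a connected base graph and every link of co-dimension $2$ is a $\frac{\lambda}{d-1}$-expander. For $\kappa\ge1$, $X$ is \textbf{$\kappa$-independent} if every link of co-dimension $m\ge2$ is a $\frac{\kappa-1}{m-1}$-expander. This is spectral independence \cite{ALO20}. A $\lambda$-TD complex is $\frac1{1-\lambda}$-independent.

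A function $F:X(d)\to\R$ has \textbf{bounded differences} if $|F(s)-F(s')|\le1$ whenever $|s\cap s'|=d-1$. The \textbf{noise operator} $T_\rho$ keeps each vertex of $s$ independently with probability $\rho$, and resamples the rest from the link of the kept face.

\subsection{Concentration}

\begin{theorem}[Bounded Differences]\label{thm:main}
There is a universal $c\in(0,1)$ such that for every $d$-uniform $\lambda$-TD complex and every $F$ with bounded differences:
\begin{enumerate}
\item For $0\le y\le d$, \ $\Pr[|F-\E F|\ge y]\le2\exp\big(-c(1-\lambda)y^2/d\big)$.
\item For $y\ge d$, \ $\Pr[|F-\E F|\ge y]\le2\exp(-c_\lambda y)$, where $c_\lambda>0$ depends only on $\lambda$.
\end{enumerate}
\end{theorem}

Product measures show that $y^2/d$ is optimal. The factor $1-\lambda$ is needed already for linear functions \cite[Proposition 1.2]{DHRT26}, and at $\lambda=1$ there is no concentration \cite{DH24}. If $F$ is $1$-Lipschitz in Hamming distance, then Item 1 covers its whole range. In general the Gaussian tail must stop. In a uniformly weighted bounded-degree family, balls of the down-up walk grow by a bounded factor per step, so the distance from a fixed face has only an exponential tail.

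\paragraph{Proof Overview.} Let $A$ and $B$ be sets on which $F$ differs by at least $y$, and put $\Phi=\log\frac1{\mu(A)\mu(B)}$. Following an idea of \cite{DH24}, we pin vertices one at a time while keeping both sets large. There are two new ingredients.

The first is that a TD complex is dominated by a P\'olya urn. This gives the sharp rate at which $\Phi$ grows under pinning. We reach a link of co-dimension $h\approx\sqrt{d\Phi/(1-\lambda)}$ in which both sets have measure at least $e^{-h}$.

That link may still have enormous diameter, so we must show that such sets are within $O(h)$ steps of each other. The second ingredient does this. It is a comparison theorem: a measure that is close to $\mu$ in every link of co-dimension one must have a vertex distribution that overlaps $\mu_1$.

\subsection{Reverse Hypercontractivity and Sampling}

\begin{theorem}[Reverse Hypercontractivity]\label{thm:rhc}
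Let $X$ be $\kappa$-independent and $\rho\in(0,1)$. For all $f,g:X(d)\to\R_{\ge0}$,
\[
\langle f,T_\rho g\rangle\ge\|f\|_p\|g\|_p,\qquad p=(1-\rho)^{18\kappa}.
\]
Conversely, let $K\ge1$. If every link of a complex satisfies this inequality for all $\rho$ with $p=(1-\rho)^K$, then the complex is $K$-independent.
\end{theorem}

\begin{theorem}[Bernstein Sampling]\label{thm:sampling}
Let $X$ be $\kappa$-independent and $1\le i\le k\le d$. Let $f:X(i)\to\R$ have variance $\sigma^2$ and satisfy $|f-\E f|\le M$. For every $\eps>0$,
\[
\Pr_{s\sim\mu_k}\Big[\E_{t\subseteq s}f(t)\ge\E f+\eps\Big]\le\exp\Big(-\frac{k}{72\kappa i}\cdot\frac{\eps^2}{2\sigma^2+M\eps}\Big).
\]
\end{theorem}

\paragraph{Proof Overview.} On sparse complexes the relative entropy of the vertex marginal need not be an $O(1/d)$ fraction of the total. We show that this becomes true if the marginal is measured in Le Cam's divergence, which is bounded. That weaker inequality suffices to differentiate $\|f\|_p\|g\|_p$ along the process that reveals a face.

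\subsection{Degree Lower Bounds}

\begin{theorem}\label{thm:degree}
Fix $\kappa$ and let $d$ be sufficiently large. If $X$ is $d$-uniform and $\kappa$-independent, and $\mu_1(v)\le e^{-d}$ for every vertex $v$, then some vertex lies in at least $d^{\,d/(10^5\kappa)}$ top faces.
\end{theorem}

The hypothesis on $\mu_1$ holds for all large members of any uniformly weighted bounded-degree family. Some such hypothesis is needed to exclude $\{0,1\}^d$.

\section{Related Work}

\paragraph{Concentration on HDX.} Dinur and Kaufman \cite{DK17} proved Chebyshev-type bounds. For lifted functions with values in $[0,1]$, the tail $\exp(-\Omega(\eps^2k/i))$ is due to \cite{DH24} on `nice' complexes. On all $\lambda$-TD complexes it is due to \cite{DHRT26}, with the sharp factor $1-\lambda$. That paper also derives a Chernoff bound under spectral independence, and \cite{BT26} gives a large deviation bound for functions of small mean. Theorem \ref{thm:sampling} adds to these only the dependence on the variance. Basu and Hopkins \cite{BH26} prove stronger tails for pseudorandom lifted functions.

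For general $F$, the exponential bound of \cite[Section 7.1]{DH24} applies to a wider class than ours, in which only the sum of squared differences is bounded. Reverse hypercontractivity for the down-up walk \cite{DH24} also yields $e^{-\Omega_\eps(d)}$ tails at $y=\eps d$ for Hamming-Lipschitz functions, with unspecified dependence on $\eps$. It does not control general bounded-difference functions, because faces that are close in Hamming distance can be far apart in the down-up walk.

\paragraph{Entropy methods.} Gaussian concentration for Lipschitz functions is known for matroids \cite{CGM19} and under entropic independence \cite{AJKPV22}. Spectral independence gives entropy contraction when marginals are bounded below \cite{CLV21,GP26}. Reverse hypercontractivity follows from modified log-Sobolev inequalities \cite{MOS13}. These hypotheses fail for bounded-degree families.

\paragraph{Borrowed ideas.} Lemmas \ref{lem:urn} and \ref{lem:ratio} differentiate at a maximizer and then induct on links. This method comes from the hitting-set theorem of \cite{DHRT26}, which builds on \cite{ALOV19}. The tight example in \cite{DHRT26} is a Beta mixture, that is, a two-color P\'olya urn. Bounding a moment generating function through tilted complexes is also from \cite{DHRT26}. Lemma \ref{lem:fields} uses the field dynamics decomposition \cite{CFYZ21,CE22}, in the spirit of \cite{AKV24}. The chain rule in Proposition \ref{prop:lecam} is an analog of Jayram's for Hellinger distance \cite{Jay09}. Differentiating a norm in its exponent goes back to Gross \cite{Gro75}.

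\section*{Open questions}
\begin{enumerate}
\item Our constant $c_\lambda$ for $y>d$ is poor. Can it be taken to be $\Omega(1-\lambda)$?
\item Does spectral independence alone imply \eqref{eq:question} for Hamming-Lipschitz functions? Our proof uses the stronger expansion of the top links.
\item Can Theorem \ref{thm:degree} be improved to $2^{\Omega(d^2)}$? This is known under regularity assumptions \cite{DH24,DHRT26}.
\end{enumerate}

\section*{Roadmap}
Section \ref{sec:prelim} fixes notation. Section \ref{sec:conc} proves Theorem \ref{thm:main}. Section \ref{sec:rhc}, which is independent of it, proves Theorems \ref{thm:rhc} and \ref{thm:sampling}. Section \ref{sec:degree} proves Theorem \ref{thm:degree}.

\section{Preliminaries and Notation}\label{sec:prelim}

Unmarked expectations are under $\mu$ or the relevant $\mu_j$, and $\E^t$ is expectation in the link of $t$. When we work inside one link, we call its measure $\mu$ again. The base graph walk is $Pf(v)=\E_{\mu^v_1}f$, and $\gamma$-expansion says
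\begin{equation}\label{eq:exp}
\langle f,Pf\rangle\le(\E f)^2+\gamma\Var f .
\end{equation}

\paragraph{Densities and entropy.} For another distribution $\nu$ on top faces, define $\nu_j$ and $\nu^t$ as for $\mu$. Its \emph{vertex density} is $a=\nu_1/\mu_1$. If $\nu\propto G\mu$, then
\begin{equation}\label{eq:density}
a(v)=\E^vG/\E G .
\end{equation}
Write $D(\nu)=\E_\nu\log(\nu/\mu)$. We use the variational inequality $\log\E e^G\ge\E_\nu G-D(\nu)$, and the chain rule $D(\nu)=D(\nu_j)+\E_{t\sim\nu_j}D(\nu^t)$, in which the terms are taken relative to $\mu_j$ and $\mu^t$.

\paragraph{Generating polynomials.} For $w:X(1)\to\R_{\ge0}$ put $w(t)=\prod_{v\in t}w(v)$. For a given $\nu$ let $Z_j(w)=\E_{t\sim\nu_j}w(t)$, so $Z_0=1$. Let $Z_j^v$ be the same polynomial for $\nu^v$. Then
\begin{equation}\label{eq:deriv}
\partial Z_j/\partial w(v)=j\,\nu_1(v)\,Z^v_{j-1}.
\end{equation}

\paragraph{Trickling down.} Links of a $\lambda$-TD complex are $\lambda$-TD. Put
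\[
N=1+(d-1)/\lambda,\qquad\alpha_m=N-m .
\]
By Oppenheim's theorem \cite{Opp18}, every link of co-dimension $m\ge2$ is a $\frac1{\alpha_m+1}$-expander. By Alev and Lau \cite{AL20}, the down-up walk on $X(d)$ has spectral gap at least $\frac1d\prod_{m=2}^d(1-\frac1{\alpha_m+1})=\frac{1-\lambda}d$. Hence every $F$ with bounded differences satisfies
\begin{equation}\label{eq:var}
\Var F\le\frac{d}{2(1-\lambda)} .
\end{equation}

\paragraph{Spectral independence.} Expanding the variance shows that $X$ is $\kappa$-independent exactly when every link, of co-dimension $m$ say, satisfies the first inequality below for all $f$. By duality, this is equivalent to the second holding for all $G$.
\begin{equation}\label{eq:SI}
\Var\Big(\sum_{v\in s}f(v)\Big)\le\kappa\,\E\sum_{v\in s}f(v)^2,\qquad m\Var_{v\sim\mu_1}(\E^vG)\le\kappa\Var G .
\end{equation}
Links and skeletons of a $\kappa$-independent complex are $\kappa$-independent.

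\paragraph{The revealing process.} Draw $s\sim\mu$, give its vertices independent rate-one exponential clocks, and let $t_\tau$ be the set of vertices that have rung by time $\tau$. Given the history, $s\setminus t_\tau$ has law $\mu^{t_\tau}$. So $t_\tau$ is a Markov chain that jumps from a face $t$ of co-dimension $m$ to $t\cup v$ at rate $m\mu^t_1(v)$. If $e^{-\tau}=1-\rho$, then $\langle f,T_\rho g\rangle=\E[\E^{t_\tau}f\cdot\E^{t_\tau}g]$.

\section{Concentration on HDX}\label{sec:conc}

Theorem \ref{thm:main} rests on two propositions. The first controls the cost of pinning a vertex. Its leading coefficient $\frac1m+\frac1\alpha$ has to be exact, since any constant-factor loss would compound over the scales.

\begin{proposition}[Overlap]\label{prop:overlap}
Consider a link of co-dimension $m$ in a $\lambda$-TD complex. Let $\alpha=\alpha_m$ and $\eps=\sqrt{1/m+1/\alpha}$. Let $\nu,\nu'$ be distributions on its top faces with vertex densities $a,b$, and set
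\[
z=\eps^2(1+12\eps)\big(D(\nu)+D(\nu')+2\big).
\]
If $\eps\le\frac1{12}$ and $z\le\frac12$, then $\E[ab]\ge\exp(-z-2\alpha z^2/N)$.
\end{proposition}

The second handles the link that we eventually reach.

\begin{proposition}[Small Links]\label{prop:small}
Suppose all links of an $m$-uniform complex are $\gamma$-expanders, where $0<m\gamma\le10^{-4}$. Then every $F$ with bounded differences satisfies $\E e^{F/20}\cdot\E e^{-F/20}\le100^m$.
\end{proposition}

We first deduce the Gaussian bound from these.

\begin{proof}[Proof of Theorem \ref{thm:main}, Item 1]
Increasing $\lambda$ if necessary, assume $\lambda\ge\frac12$, and write $\eta=1-\lambda$. We may assume $\eta d\ge10^9$, since otherwise the claim is trivial for small $c$. Then $d\le N\le2d$ and $\eta d/2\le\alpha_d\le d$.

Let $A,B\subseteq X(d)$ be nonempty with $\min_AF-\max_BF\ge y$, where $y\le d$. We build a face $t$ one vertex at a time. When $t$ has co-dimension $m$, put
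\[
\Phi_m=2+\log\frac1{\mu^t(A)\mu^t(B)},\qquad Q_m=\frac{m\Phi_m}{\alpha_m},\qquad\eps_m^2=\frac1m+\frac1{\alpha_m}=\frac N{m\alpha_m}.
\]
Let $h=\lceil10\sqrt{NQ_d}\,\rceil$. Since $Q_d\ge2$, we have $10^5\le h\le22\sqrt{d\Phi_d/\eta}$. We claim that $y\le2\cdot10^4h$. This is clear unless $h\le d/(2\cdot10^4)$, which we now assume.

We show by induction that $Q_m\le2Q_d$ can be maintained from $m=d$ down to $m=h$. Given $t$ of co-dimension $m>h$, apply Proposition \ref{prop:overlap} to $\mu^t(\cdot\mid A)$ and $\mu^t(\cdot\mid B)$. Its hypotheses hold, because $\eps_m\le\frac1{12}$ and
\[
z\le2\eps_m^2\Phi_m=2NQ_m/m^2\le0.04.
\]
Add to $t$ a vertex maximizing $ab$. By \eqref{eq:density},
\[
\Phi_{m-1}\le\Phi_m+z+\frac{2\alpha_mz^2}N\le\Phi_m\Big(1+\eps_m^2+12\eps_m^3+\frac{8NQ_m}{m^3}\Big).
\]
Since $(1+\eps_m^2)\frac{m-1}{\alpha_m+1}\le\frac m{\alpha_m}$, it follows that
\[
Q_{m-1}\le Q_m\exp\big(12\eps_m^3+16NQ_d/m^3\big).
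\]
Summed over $h<m\le d$, these exponents total at most
\[
24\sqrt2\,\big(h^{-1/2}+(\alpha_d-1)^{-1/2}\big)+8NQ_d/h^2\le0.25+0.08<\log2 .
\]
This closes the induction.

At co-dimension $h$ we have $\Phi_h\le2NQ_d/h\le h/50$. All links inside the link of $t$ are $\frac2d$-expanders, so Proposition \ref{prop:small} applies and gives
\[
\mu^t(A)\mu^t(B)e^{y/20}\le\E^te^{F/20}\cdot\E^te^{-F/20}\le100^h .
\]
Thus $y\le100h$, which proves the claim. Recalling the upper bound on $h$, there is a universal $c_0>0$ with
\[
\mu(A)\mu(B)\le e^2\exp(-c_0\eta y^2/d).
\]

By \eqref{eq:var}, the set $B=\{F\le\E F+\sqrt{d/\eta}\}$ has measure at least $\frac12$. Hence for $2\sqrt{d/\eta}\le y\le d$,
\[
\Pr[F\ge\E F+y]\le2e^2\exp(-c_0\eta y^2/4d).
\]
The same holds for $-F$. For small enough $c$ the stated bound follows from these when $\eta y^2/d$ is large, and it is trivial otherwise.
\end{proof}

\subsection{Domination by the P\'olya Urn}

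Write $(\alpha)_j=\alpha(\alpha+1)\cdots(\alpha+j-1)$. The right side of the next inequality is the generating function of the P\'olya urn with initial weights $\alpha\mu_1$.

\begin{lemma}\label{lem:urn}
Consider a link of co-dimension $m\ge1$ in a $\lambda$-TD complex. Let $\alpha=\alpha_m$, and let $Z_j$ be the generating polynomials of $\mu$. For every $w$ with values in $[0,1)$,
\[
\mathcal Z(w):=\sum_{j=0}^m\frac{(\alpha)_j}{j!}Z_j(w)\le e^{\alpha\E\ell},\qquad\text{where }\ell=-\log(1-w).
\]
\end{lemma}

\begin{proof}
We induct on $m$. The case $m=1$ is $1+\alpha\E w\le e^{\alpha\E\ell}$.

Let $m\ge2$. The function $\mathcal Z(w)e^{-\alpha\E\ell}$ tends to $0$ when any coordinate tends to $1$, so it has a maximizer $w$. It suffices to prove the inequality there, and we may assume $w\ne0$.

By \eqref{eq:deriv}, $\partial\mathcal Z/\partial w(v)=\alpha\mu_1(v)\mathcal Z^v$, where $\mathcal Z^v$ is the corresponding sum for the link of $v$, with parameter $\alpha+1=\alpha_{m-1}$. At each $v$ with $w(v)>0$, stationarity and the inductive hypothesis give
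\[
\mathcal Z=(1-w(v))\mathcal Z^v\le\exp\big((\alpha+1)P\ell(v)-\ell(v)\big).
\]
Now \eqref{eq:exp} with $\gamma=\frac1{\alpha+1}$ says that $\langle\ell,(\alpha+1)P\ell-\ell\rangle\le\alpha(\E\ell)^2$. So some $v$ with $\ell(v)>0$ has $(\alpha+1)P\ell(v)-\ell(v)\le\alpha\E\ell$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:overlap}]
Put $\bar m=(1-2\eps)m$ and $r=\bar m/(\bar m+\alpha)$. Let $J$ be negative binomial, with $\Pr[J=j]=\frac{(\alpha)_j}{j!}r^j(1-r)^\alpha$. It has mean $\bar m$ and variance $\bar m(\bar m+\alpha)/\alpha\le\eps^2m^2$. By Chebyshev's inequality, $(1-4\eps)m\le J\le m$ with probability at least $\frac34$.

Set $u=ra+1-r$ and $w=ra/u$. Both $I=\E[a\log(a/u)]$ and $I'=-\E\log u$ are relative entropies, so they are nonnegative. By the variational inequality, $Z_j(w)\ge r^je^{jI-D(\nu)}$ for all $j\le m$. Since $1-w=(1-r)/u$, Lemma \ref{lem:urn} gives
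\[
\tfrac34\exp\big((1-4\eps)mI-D(\nu)\big)\le e^{-\alpha I'} .
\]
Therefore
\[
D(\nu)+1\ge(1-4\eps)(\bar mI+\alpha I')=(1-4\eps)\frac{\bar m\alpha}{\bar m+\alpha}\,\E\Psi(a),\qquad\Psi(a):=\frac{ra\log a-u\log u}{r(1-r)} .
\]
We have $\frac{\bar m\alpha}{\bar m+\alpha}\ge(1-2\eps)\eps^{-2}$ and $(1-6\eps)^{-1}\le1+12\eps$. The same argument applies to $\nu'$, so
\begin{equation}\label{eq:psi}
\E\Psi(a)+\E\Psi(b)\le z .
\end{equation}

Next we bound $\Psi$ from below. We have $\Psi(1)=0$, and $\Psi'(a)=\frac{\log(a/u)}{1-r}$ has the sign of $a-1$. Let $\tau=\frac{1+r}2$ and $\hat a=1+\tau(a-1)>0$. The inequality $|\log(a/u)|\ge\frac{2|a-u|}{a+u}$ gives $|\Psi'(a)|\ge|a-1|/\hat a$. Integrating,
\[
\tau^2\Psi(a)\ge\hat a-1-\log\hat a .
\]
Define $\hat b$ in the same way. Since $\E\hat a=\E\hat b=1$, \eqref{eq:psi} and Jensen's inequality give
\[
e^{-\tau^2z}\le\E[\hat a\hat b]=1-\tau^2(1-\E[ab]).
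\]
It follows that
\[
\E[ab]\ge1-\int_0^ze^{-\tau^2x}\,dx\ge e^{-z}-\tfrac12(1-\tau^2)z^2\ge\exp\big(-z-(1-\tau^2)z^2\big),
\]
where the last step uses $z\le\frac12$. Finally, $1-\tau^2\le1-r\le2\alpha/N$.
\end{proof}

\subsection{Comparison in Small Links}

The next lemma turns information about links of co-dimension one into information about vertices. The measure $\nu$ is not assumed to expand.

\begin{lemma}\label{lem:ratio}
Suppose all links of an $m$-uniform complex $(X,\mu)$ are $\gamma$-expanders, with $\gamma>0$. Let $\nu$ be a positive distribution on $X(m)$ with $\nu^t\le K\mu^t$ for every $t\in X(m-1)$, and let $Z_j$ be the generating polynomials of $\nu$. For every $w:X(1)\to[0,1]$,
\[
Z_m(w)\le K\big(e^{1/20}\,\E_{\mu_1}w+720m\gamma\big)\,Z_{m-1}(w).
\]
\end{lemma}

\begin{proof}
Let $\theta=\frac1{20}$, $\varphi(w)=we^{\theta w}$ and $x=\E_{\mu_1}\varphi(w)$. Define a convex $C^1$ function by
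\[
H(u)=0\ \ (u\le1),\qquad H(u)=\tfrac12(u-1)^2\ \ (1\le u\le2),\qquad H(u)=u-\tfrac32\ \ (u\ge2),
\]
and set
\[
R_m(x)=60m\gamma\Big(H\Big(\frac x{60m\gamma}\Big)+12-\frac{10}m\Big).
\]
Since $R_m(x)\le x+720m\gamma$, it suffices to prove $Z_m\le KR_m(x)Z_{m-1}$. We induct on $m$. For $m=1$ we have $Z_1\le Kx\le KR_1(x)$.

Suppose the claim fails for some $m\ge2$. For small $\xi>0$, the ratio $Z_m/(R_m(x)(Z_{m-1}+\xi))$ then has maximum $K'>K$ over the cube. Choose a maximizer $w$ of minimal support $S$. Then $S$ is nonempty. Also $Z^v_{m-2}>0$ for each $v\in S$, since otherwise setting $w(v)=0$ would preserve $Z_m$ and $Z_{m-1}$ without increasing $R_m(x)$.

For $v\in S$ define
\[
\pi(v)=\frac{\nu_1(v)w(v)Z^v_{m-2}}{Z_{m-1}+\xi},\qquad q(v)=\frac{\mu_1(v)\varphi(w(v))}x,\qquad u_v=\frac{P(\varphi\circ w)(v)}{60(m-1)\gamma},
\]
and let $u=x/(60m\gamma)$. Here $\pi>0$ on $S$, $\sum\pi(v)\le1$, and $q$ is a probability distribution on $S$. Put
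\[
G(\zeta)=H(\zeta)-H(u)-\frac{10}{m(m-1)} .
\]

\emph{The first-order condition.} We are free to decrease $w(v)$ for $v\in S$. So the derivative of $Z_m-K'R_m(x)(Z_{m-1}+\xi)$ in $w(v)$ is nonnegative. By \eqref{eq:deriv}, this says
\[
m\nu_1(v)Z^v_{m-1}\ge K'\Big((m-1)\nu_1(v)Z^v_{m-2}R_m(x)+(Z_{m-1}+\xi)H'(u)\mu_1(v)\varphi'(w(v))\Big).
\]
By induction, $Z^v_{m-1}\le K'R_{m-1}(60(m-1)\gamma u_v)Z^v_{m-2}$. We also have $w\varphi'(w)=(1+\theta w)\varphi(w)$. Substituting these and rearranging,
\begin{equation}\label{eq:kkt}
\pi(v)\,G(u_v)\ge\frac{uH'(u)}{m-1}\,q(v)\,(1+\theta w(v))\qquad(v\in S).
\end{equation}

\emph{The spectral condition.} Let $\bar w=\E_qw$. By \eqref{eq:exp}, $\E_qP(\varphi\circ w)\le x+\gamma e^\theta\bar w$. Since $e^\theta/60\le\theta/2$, this gives
\[
\E_qu_v\le u+\delta,\qquad\delta:=\frac{u+\theta\bar w/2}{m-1}.
\]
If $u\ge2$, then $H(u+\delta)-H(u)=H'(u)\delta$. If $u<2$, the error in this identity is at most $\delta^2/2\le\frac9{2(m-1)^2}\le\frac9{m(m-1)}$. In either case
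\begin{equation}\label{eq:taylor}
G(u+\delta)<H'(u)\delta .
\end{equation}

\emph{The contradiction.} Suppose first that $u\le1$, so $H'(u)=0$. Some $v\in S$ has $u_v\le u+\delta$. Since $G$ is nondecreasing, \eqref{eq:taylor} gives $G(u_v)<0$, contrary to \eqref{eq:kkt}.

Now suppose $u>1$. Then \eqref{eq:kkt} gives $G(u_v)>0$ on $S$. On the half-line $\{G>0\}$ the function $\log G$ is increasing and concave, because $G'/G$ decreases on both pieces of $H$ there. Divide \eqref{eq:kkt} by $G(u_v)$ and sum over $S$. Using Jensen's inequality, the bound $\log(1+\theta w)\ge\theta w/2$, and \eqref{eq:taylor}, we get
\[
1\ge\frac{uH'(u)}{m-1}\,\E_q\frac{1+\theta w(v)}{G(u_v)}\ge\frac{uH'(u)}{m-1}\cdot\frac{e^{\theta\bar w/2}}{G(u+\delta)}>\frac{u(1+\theta\bar w/2)}{u+\theta\bar w/2}\ge1 ,
\]
which is absurd.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small}]
Let $\nu\propto e^{F/20}\mu$ have vertex density $a$. By bounded differences, Lemma \ref{lem:ratio} applies with $K=e^{1/20}$. Let $T=\{a<\frac1{10}\}$ and $\beta=\mu_1(T)$. Take $w=\frac12$ on $T$ and $w=1$ elsewhere. Writing $n=|s\cap T|$, and using that $2^{-n}$ and $n$ are negatively correlated,
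\[
\frac{Z_{m-1}(w)}{Z_m(w)}=\frac{\E_\nu[2^{-n}(1+n/m)]}{\E_\nu2^{-n}}\le1+\nu_1(T)\le1+\frac\beta{10} .
\]
The lemma now gives
\[
1\le e^{1/20}\big(e^{1/20}(1-\beta/2)+0.072\big)(1+\beta/10).
\]
For $\beta\ge\frac12$ the right side is below $0.96$. Hence $\beta<\frac12$.

The same holds for the vertex density $b$ of the measure proportional to $e^{-F/20}\mu$. So some vertex has $a(v)b(v)\ge\frac1{100}$. By \eqref{eq:density},
\[
\E e^{F/20}\cdot\E e^{-F/20}\le100\,\E^ve^{F/20}\cdot\E^ve^{-F/20}.
\]
The proposition follows by induction on $m$, since the product equals $1$ when $m=0$.
\end{proof}

\subsection{Deviations Beyond $d$}

\begin{proof}[Proof of Theorem \ref{thm:main}, Item 2]
For $d$ bounded in terms of $\lambda$, the claim is the bound $\exp(-\Omega_\lambda(y/\sqrt d))$ of \cite[Section 7.1]{DH24}. So let $d$ be large. Put $\eta=1-\lambda$ and $\beta=c\eta/100$, with $c$ from Item 1. Choose $\delta\in(0,\beta]$ such that $\binom mj\le e^{\beta m/8}$ whenever $j\le\delta m$. We work in a link of co-dimension $m\ge m_0:=\lfloor d/(2\cdot10^4)\rfloor$, and take $1\le j\le\delta m$.

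\emph{Small sets have a sparse link.} We claim that if $0<\mu(A)<2^{-j}e^{-\beta m}$, then some $j$-face $t$ has $0<\mu^t(A)\le e^{-\beta m}$. Suppose not. For $t$ contained in a member of $A$, let $S_t$ be the set of vertices $v\notin t$ such that $t\cup v$ is also contained in a member of $A$. Let $e_t=1-\mu^t_1(S_t)$.

If $|t|=j$, then $e_t\le\frac14$. Indeed, otherwise Item 1 applied to $|s\cap S_t|$ would give $\mu^t(A)\le2e^{-c\eta m/32}<e^{-\beta m}$. If $|t|=i<j$, then $S_{t\cup v}\subseteq S_t$ for each $v\in S_t$. Applying \eqref{eq:exp} to the indicator of $S_t$ gives
\[
e_t\le\frac{\alpha_m+i+1}{\alpha_m+i}\max_{v\in S_t}e_{t\cup v}.
\]
These factors telescope, and $j\le\alpha_m$, so every $e_t$ is at most $\frac12$. Thus a random $j$-face lies in a member of $A$ with probability at least $2^{-j}$. Then $\mu(A)\ge2^{-j}e^{-\beta m}$, a contradiction.

Apply the claim repeatedly, each time removing from $A$ the members that contain $t$. This partitions any such $A$ into sets $A_t$, indexed by distinct $j$-faces, whose members contain $t$ and which satisfy $\mu^t(A_t)\le e^{-\beta m}$.

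\emph{Moving down the complex.} Call $m$ \emph{$r$-good} if $\log\E e^{r(F-\E F)}\le5m$ in every link of co-dimension $m$, for all $F$ with bounded differences. By Proposition \ref{prop:small} and Jensen's inequality, $m_0$ is $\frac1{20}$-good.

Suppose $m-j$ is $r$-good with $r\le1$, and put $r'=\beta r/40$. By Item 1, the set $A=\{F\ge\E F+m\}$ is small enough to be partitioned as above. Cauchy--Schwarz in each link, followed by Jensen's inequality, gives
\[
\E[e^{r'F}1_A]\le\binom mj\E_{t\sim\mu_j}\Big[e^{-\beta m/2}\big(\E^te^{2r'F}\big)^{1/2}\Big]\le\binom mje^{-\beta m/2+5mr'/r}\,\E e^{r'F}\le\tfrac12\,\E e^{r'F}.
\]
Hence $\E e^{r'(F-\E F)}\le2e^{r'm}$, and in particular $m$ is $r'$-good.

After $O(1/\delta)$ such steps we reach $m=d$, with $r'$ bounded below in terms of $\lambda$. So $\Pr[F\ge\E F+y]\le2e^{-r'(y-d)}$, and likewise for $-F$. This handles $y\ge2d$, and Item 1 at $y=d$ handles $d\le y\le2d$.
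\end{proof}

\section{Reverse Hypercontractivity and Sampling}\label{sec:rhc}

For a probability density $g$, Le Cam's divergence is $\Delta(g)=\E\frac{(g-1)^2}{g+1}$. It satisfies
\[
\E(\sqrt g-1)^2\le\Delta(g)\le2\E(\sqrt g-1)^2\le2\E[g\log g].
\]
Both theorems of this section follow from the next inequality.

\begin{proposition}\label{prop:lecam}
Let $X$ be $d$-uniform and $\kappa$-independent. Let $\nu$ be any distribution on $X(d)$, and put $g_i=\nu_i/\mu_i$. Then
\[
\Delta(g_1)\le\frac{9\kappa}dD(\nu),\qquad\text{and}\qquad\Delta(g_i)\le\frac{72\kappa i}dD(\nu)\quad(1\le i\le d).
\]
\end{proposition}

We defer its proof to the end of the section.

\begin{proof}[Proof of Theorem \ref{thm:rhc}]
Let $a,b$ be the vertex densities of distributions $\nu,\nu'$ in a link of co-dimension $m$. We have $\E[ab]\ge(\E\sqrt{ab})^2\ge1-\E(\sqrt a-\sqrt b)^2$. So Proposition \ref{prop:lecam} gives
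\begin{equation}\label{eq:ab}
1-\E[ab]\le2\Delta(a)+2\Delta(b)\le\frac{18\kappa}m\big(D(\nu)+D(\nu')\big).
\end{equation}

By continuity we may assume $f,g>0$. Define
\[
W(t,p)=(\E^tf^p)^{1/p}(\E^tg^p)^{1/p},\qquad p(\tau)=(1-\rho)^{18\kappa}e^{18\kappa\tau}.
\]
Run the revealing process until $e^{-\tau}=1-\rho$, when $p(\tau)=1$. The quantity $\E\,W(t_\tau,p(\tau))$ starts at $\|f\|_{p(0)}\|g\|_{p(0)}$ and ends at $\langle f,T_\rho g\rangle$. We show that it is nondecreasing.

At a face $t$ of co-dimension $m\ge1$, let $\nu\propto f^p\mu^t$ and $\nu'\propto g^p\mu^t$, with vertex densities $a,b$. Then
\[
\partial_p\log W=\frac{D(\nu)+D(\nu')}{p^2},\qquad\frac{W(t\cup v,p)}{W(t,p)}=(a(v)b(v))^{1/p}.
\]
So the drift of $W$ at $t$ equals
\[
W\cdot\Big(\frac{18\kappa}p\big(D(\nu)+D(\nu')\big)+m\big(\E(ab)^{1/p}-1\big)\Big).
\]
For $p\le1$ we have $x^{1/p}-1\ge(x-1)/p$, so the drift is nonnegative by \eqref{eq:ab}. At co-dimension $0$ the drift vanishes. This proves the inequality.

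For the converse, fix a link of co-dimension $m$ and a function $G$ of mean zero on it. Take $f=1+\eps G$ and $g=1-\eps G$. Comparing the terms of order $\eps^2$ gives
\[
\langle G,T_\rho G\rangle\le(1-p)\Var G\le K\rho\Var G.
\]
The left side is at least $m\rho(1-\rho)^{m-1}\Var_v(\E^vG)$. Letting $\rho\to0$ gives the second inequality in \eqref{eq:SI}, with $K$ in place of $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sampling}]
Passing to a skeleton, assume $k=d$. Assume also that $\E f=0$ and that the event $A$ in question is nonempty. Take $\nu=\mu(\cdot\mid A)$, and let $g=g_i$ and $z^2=\Delta(g)\,\E[(g+1)f^2]$. By Cauchy--Schwarz,
\[
z\ge\E[|g-1||f|]\ge\eps.
\]
It also follows that $\E[(g+1)f^2]\le2\sigma^2+Mz$. Therefore
\[
\frac{\eps^2}{2\sigma^2+M\eps}\le\frac{z^2}{2\sigma^2+Mz}\le\Delta(g)\le\frac{72\kappa i}k\log\frac1{\mu(A)} .\qedhere
\]
\end{proof}

It remains to prove Proposition \ref{prop:lecam}. We first show that spectral independence survives small external fields.

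\begin{lemma}\label{lem:fields}
If $\mu$ is $\kappa$-independent and $1\le w\le e^{1/(3\kappa)}$, then the measure proportional to $w(s)\mu(s)$ is $3\kappa$-independent.
\end{lemma}

\begin{proof}
Let $K(\theta)$ be the least $K\ge1$ such that all these measures with $1\le w\le e^\theta$ are $K$-independent. It is continuous in $\theta$, and $K(0)\le\kappa$.

Fix such a $w$, and let $G(s)=\sum_{v\in s}f(v)$. Run the revealing process for the tilted measure, and take all expectations under that measure. The function $V(\tau)=\E\Var(G\mid t_\tau)$ has derivative $-\E[m\Var_v(\E^{t_\tau\cup v}G)]$, where $m=d-|t_\tau|$. By \eqref{eq:SI} this is at least $-K(\theta)V(\tau)$. Hence $\Var G\le e^{\theta K(\theta)}V(\theta)$.

Let $t'\subseteq t_\theta$ consist of the vertices $v$ that ring before time $\log w(v)$. The joint law of $(s,t')$ is proportional to $\mu(s)\prod_{v\in t'}(w(v)-1)$. So, given $t'$, the face $s\setminus t'$ has the \emph{untilted} law $\mu^{t'}$. Moreover $t'$ is independent of $s$ given $t_\theta$. Thus
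\[
V(\theta)\le\E\Var(G\mid t')\le\kappa\,\E\sum_{v\in s}f(v)^2 .
\]
The same argument applies in every link, so $K(\theta)\le\kappa e^{\theta K(\theta)}$. Since $e<3$, this rules out $K(\theta)=3\kappa$ for $\theta\le\frac1{3\kappa}$. The lemma follows by continuity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lecam}]
Let $|f|\le\frac1{6\kappa}$ and $G=\sum_{v\in s}f(v)$. For $r\in[0,1]$ let $\E_r$ denote expectation under the measure proportional to $e^{rG}\mu$. This measure is $3\kappa$-independent by Lemma \ref{lem:fields}, since rescaling $w$ has no effect.

Put $\psi(r)=\log\E e^{rG}$ and $q(r)=\E_r\sum_{v\in s}f(v)^2$. By \eqref{eq:SI}, $\psi''\le3\kappa q$. By \eqref{eq:SI} and Cauchy--Schwarz,
\[
q'=\Cov_r\Big(\sum f^2,G\Big)\le3\kappa\|f\|_\infty q\le q/2.
\]
Since $\int_0^1(1-r)e^{r/2}dr<\frac23$, Taylor's formula gives $\psi(1)\le d(\E f+2\kappa\E f^2)$. Now take $f=\frac1{6\kappa}\cdot\frac{g_1-1}{g_1+1}$. The variational inequality yields
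\[
\frac{D(\nu)}d\ge\E[(g_1-1)f]-2\kappa\E f^2\ge\Big(\frac1{6\kappa}-\frac1{18\kappa}\Big)\Delta(g_1)=\frac{\Delta(g_1)}{9\kappa}.
\]

For higher levels, write $g_{j+1}(t\cup v)=x\,a(v)$, where $x=g_j(t)$ and $a$ is the vertex density of $\nu^t$. Since $\frac{(x-1)^2}{x+1}=x-3+\frac4{1+x}$ and $\E a=1$,
\[
\E_v\frac{(xa-1)^2}{xa+1}-\frac{(x-1)^2}{x+1}=4\,\E_v\frac{x^2(a-1)^2}{(1+x)^2(1+xa)}\le4x\,\Delta(a).
\]
Average over $t\sim\mu_j$, apply the first bound in each link, and use the chain rule for $D$. This gives
\[
\Delta(g_{j+1})-\Delta(g_j)\le\frac{36\kappa}{d-j}D(\nu).
\]
Summing over $j<i$ proves the claim for $i\le d/2$. For $i>d/2$ it follows from $\Delta(g_i)\le2D(\nu)$.
\end{proof}

\section{A Degree Lower Bound for HDX}\label{sec:degree}

The earlier bounds count vertices in links, which requires regularity. We use the entropy of the links instead.

\begin{proof}[Proof of Theorem \ref{thm:degree}]
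Let $\deg(X)$ be the largest number of top faces containing a vertex. Let $(v_1,\dots,v_d)$ be a randomly ordered face, and let $h_j$ be the Shannon entropy of $v_{j+1}$ given $v_1,\dots,v_j$. Then $\sum_{j=1}^{d-1}h_j\le\log(\deg(X)(d-1)!)$. Also $h_j\ge\log(d-j)$, because $\mu^t_1\le\frac1{d-j}$ for $t\in X(j)$. Therefore
\begin{equation}\label{eq:deg}
\log\deg(X)\ge\sum_{1\le j\le\sqrt d}(h_j-\log d).
\end{equation}

Fix $j\le\sqrt d$, and put $L=d/(100\kappa j)$ and $\beta=e^{-L}$. We claim that $h_j\ge L/200$. Suppose not, and call $v$ \emph{light} for $t$ if $\mu^t_1(v)<e^{-L/2}$. On average over $t\sim\mu_j$, the light vertices have $\mu^t_1$-mass below $\frac1{100}$. Each link has at most $e^{L/2}$ vertices that are not light.

Let $S$ contain each vertex independently with probability $\beta$. Since $\mu_1\le e^{-d}$, Chebyshev's inequality gives $\mu_1(S)\ge\beta/2$ with probability at least $\frac12$. Define
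\[
Y=\E_{t\sim\mu_j}\min\Big\{1,\frac{2\big(|t\cap S|+d\,\mu^t_1(S)\big)}{d\beta}\Big\}.
\]
Separating the event that $S$ meets $t$ or a vertex that is not light for $t$, we get $\E_SY\le\beta(j+e^{L/2})+0.02\le0.03$ for large $d$. So we can fix $S$ with $\mu_1(S)\ge\beta/2$ and $Y\le0.1$.

Let $\nu(s)=\mu(s)\,|s\cap S|/(d\mu_1(S))$. Then $D(\nu)\le L+\log2$, and
\[
g_j(t)=\frac{|t\cap S|+(d-j)\mu^t_1(S)}{d\mu_1(S)} .
\]
Hence $\E\min\{1,g_j\}\le Y\le0.1$, and so $\E|g_j-1|\ge1.8$. By Cauchy--Schwarz, $\Delta(g_j)\ge1.8^2/2>1$. But Proposition \ref{prop:lecam} gives $\Delta(g_j)\le0.72(1+(\log2)/L)<1$ for large $d$. This contradiction proves the claim.

Substituting into \eqref{eq:deg},
\[
\log\deg(X)\ge\frac{d\log d}{4\cdot10^4\kappa}-\sqrt d\log d\ge\frac{d\log d}{10^5\kappa}
\]
for sufficiently large $d$.
\end{proof}

\begin{thebibliography}{DHRT26}\small
\bibitem[AJK$^+$22]{AJKPV22} N. Anari, V. Jain, F. Koehler, H. T. Pham, T.-D. Vuong. Entropic independence: optimal mixing of down-up random walks. STOC 2022.
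\bibitem[AKV24]{AKV24} N. Anari, F. Koehler, T.-D. Vuong. Trickle-down in localization schemes and applications. STOC 2024.
\bibitem[AL20]{AL20} V. L. Alev, L. C. Lau. Improved analysis of higher order random walks and applications. STOC 2020.
\bibitem[ALO20]{ALO20} N. Anari, K. Liu, S. Oveis Gharan. Spectral independence in high-dimensional expanders and applications to the hardcore model. FOCS 2020.
\bibitem[ALOV19]{ALOV19} N. Anari, K. Liu, S. Oveis Gharan, C. Vinzant. Log-concave polynomials II. STOC 2019.
\bibitem[BH26]{BH26} A. Basu, M. Hopkins. Counting and concentration on pseudorandom hypergraphs. arXiv:2612.11299.
\bibitem[BT26]{BT26} M. Bafna, D. Tjowasi. A hitting set lemma for HDX \& applications. arXiv:2612.50563.
\bibitem[CE22]{CE22} Y. Chen, R. Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. FOCS 2022.
\bibitem[CFYZ21]{CFYZ21} X. Chen, W. Feng, Y. Yin, X. Zhang. Rapid mixing of Glauber dynamics via spectral independence for all degrees. FOCS 2021.
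\bibitem[CGM19]{CGM19} M. Cryan, H. Guo, G. Mousa. Modified log-Sobolev inequalities for strongly log-concave distributions. FOCS 2019.
\bibitem[CLV21]{CLV21} Z. Chen, K. Liu, E. Vigoda. Optimal mixing of Glauber dynamics: entropy factorization via high-dimensional expansion. STOC 2021.
\bibitem[DH24]{DH24} Y. Dikstein, M. Hopkins. Chernoff bounds and reverse hypercontractivity on HDX. FOCS 2024. arXiv:2404.10961.
\bibitem[DHRT26]{DHRT26} N. Das, M. Hopkins, A. Ray, N. Tung. Concentration on HDX: simplified and optimized. arXiv:2612.49723.
\bibitem[DK17]{DK17} I. Dinur, T. Kaufman. High dimensional expanders imply agreement expanders. FOCS 2017.
\bibitem[GP26]{GP26} H. Guo, C. Pan. Degree-free block factorization of entropy from spectral independence. arXiv:2612.46366.
\bibitem[Gro75]{Gro75} L. Gross. Logarithmic Sobolev inequalities. Amer. J. Math. 97, 1975.
\bibitem[Jay09]{Jay09} T. S. Jayram. Hellinger strikes back: a note on the multi-party information complexity of AND. RANDOM 2009.
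\bibitem[McD89]{McD89} C. McDiarmid. On the method of bounded differences. Surveys in Combinatorics, 1989.
\bibitem[MOS13]{MOS13} E. Mossel, K. Oleszkiewicz, A. Sen. On reverse hypercontractivity. Geom. Funct. Anal. 23, 2013.
\bibitem[Opp18]{Opp18} I. Oppenheim. Local spectral expansion approach to high dimensional expanders, part I: descent of spectral gaps. Discrete Comput. Geom. 59, 2018.
\end{thebibliography}

\end{document}
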